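\documentclass[11pt,oneside,a4paper]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[arrow,matrix]{xy}

\title{Stability conditions on rational surfaces and quiver moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newenvironment{pf}{\paragraph{Proof}}{\qed\par\medskip}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\D}{\operatorname{D}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\NS}{\operatorname{NS}}
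\newcommand{\add}{\operatorname{add}}
\newcommand{\ch}{\operatorname{ch}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\renewcommand{\O}{\mathcal O}
\renewcommand{\P}{\mathcal P}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\TT}{\mathcal T}
\newcommand{\FF}{\mathcal F}
\newcommand{\tensor}{\otimes}
\newcommand{\isom}{\cong}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\begin{abstract}
We show that every smooth projective rational surface has a tilting bundle
whose endomorphism algebra describes all moduli spaces of Gieseker semistable
sheaves of positive dimension, for all polarisations, as King moduli spaces of
modules. The same holds for moduli spaces of semistable objects of non-integral
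phase in any divisorial Bridgeland stability condition. The proof deforms the
polarisation towards the fibre class of a ruling without changing the
semistable objects of the given phase.
\end{abstract}

\maketitle

\section{Introduction}

A tilting bundle on a projective variety turns complexes of sheaves into
complexes of modules over a finite-dimensional algebra. Both sides have a notion
of semistability, and it is a long-standing problem to match the two, so that a
moduli space of sheaves becomes a moduli space of modules in the sense of King
\cite{ki}. On the projective plane this goes back to Barth's use of monads
\cite{ba}. It was recast in terms of Bridgeland stability by Ohkawa \cite{oh},
and by Arcara, Bertram, Coskun and Huizenga \cite{abch}, who moved a stability
condition along a wall until it reached a region governed by an exceptional
collection (see also \cite{bmw}). Arcara and Miles \cite{am} took up the problem
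for del Pezzo surfaces, and solved it for $\PP^1\times\PP^1$ and for the blow-up
of $\PP^2$ at one point. Maiorana \cite{mai} gave another treatment of sheaves on
$\PP^2$ and $\PP^1\times\PP^1$.
\smallskip

Here we solve the problem for all del Pezzo surfaces, and indeed for all
rational surfaces, with no assumption on the canonical class or the
polarisation. The precise statement is Theorem \ref{main}. We first describe the
two kinds of semistability that it compares.

\subsection*{Notation}
We work over $\C$. The letter $X$ denotes a smooth connected projective surface,
with canonical bundle $\omega_X$, canonical class $K_X$ and bounded derived
category of coherent sheaves $\D(X)$. Modules over a finite-dimensional algebra
$A$ are finite-dimensional right modules, and $\D(A)$ is their bounded derived
category. We write $\add(T)$ for the category of summands of finite direct sums
of copies of an object $T$.

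\subsection{Stability conditions on surfaces}
\label{divis}

A stability condition $\sigma=(Z,\P)$ on $\D(X)$ consists of a central charge
$Z$ and categories $\P(\phi)$ of semistable objects of phase $\phi\in\R$
\cite{br1}. We take $Z$ to be numerical and assume the support property. For an
interval $I$, the category $\P(I)$ consists of the objects whose
Harder-Narasimhan factors have phases in $I$. We use abbreviations such as
$\P(>\phi)$ for half-lines.

Take $B\in\NS(X)_\R$ and an ample class $\omega\in\NS(X)_\R$, and write
\[e^{-B}\ch(E)=\big(r(E),\,c^B(E),\,\ch_2^B(E)\big).\]
The slope of a sheaf is $\omega\cdot c^B/r$, with torsion sheaves having slope
$+\infty$. Let $\TT_{B,\omega}$ consist of the sheaves whose nonzero quotients all
have positive slope, and let $\FF_{B,\omega}$ consist of those whose nonzero
subsheaves all have slope at most $0$. Let $\A_{B,\omega}\subset\D(X)$ be the
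category of objects $E$ with $H^0(E)\in\TT_{B,\omega}$,
$H^{-1}(E)\in\FF_{B,\omega}$ and no other cohomology sheaves. There is a
stability condition $\sigma_{B,\omega}$ with
\[\P\big((0,1]\big)=\A_{B,\omega},\qquad
Z=-\ch_2^B+\frac{\omega^2}{2}\,r+i\,\omega\cdot c^B,\]
and it depends continuously on $(B,\omega)$. See \cite{br2,ab}, and
\cite[Theorem 6.10]{ms} for the statement with real classes. Stability conditions
of this form are called \emph{divisorial}.

\subsection{Tilting bundles and semistable modules}

A vector bundle $T$ on $X$ is \emph{tilting} if it classically generates $\D(X)$
and $\Ext^i(T,T)=0$ for $i>0$. The algebra $A=\End(T)$ then has finite global
dimension, and
\[\RHom(T,-)\colon\D(X)\lra\D(A)\]
is an equivalence \cite{bo}. For any line bundle $L$ the bundle $T\tensor L$ is
tilting, with the same endomorphism algebra.

Let $\theta\colon K(A)\to\R$ be a homomorphism. A module $M$ is
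\emph{$\theta$-semistable} if $\theta(M)=0$ and $\theta(N)\leq 0$ for all
submodules $N\subset M$. Up to sign this is the definition of \cite{ki}.

\begin{thm}
\label{main}
Every smooth projective rational surface $X$ has a tilting bundle $T$ with the
following property. Let $(Z,\P)$ be a divisorial stability condition, take
$0<\phi<1$, and put $\theta=\Im(e^{-i\pi\phi}Z)$. Then there is a line bundle $L$
such that the equivalence
\[\RHom(T\tensor L,-)[1]\colon\D(X)\lra\D(A),\qquad A=\End(T),\]
identifies $\P(\phi)$ with the category of all $\theta$-semistable $A$-modules.
\end{thm}

Here $\theta$ is transported to $K(A)$ by the equivalence. The algebra $A$
depends only on $X$. After replacing it by a Morita equivalent algebra, it is
given by a quiver with relations.

\subsection{Moduli spaces}

For a dimension vector $d$, let $\Rep(A,d)$ be the affine scheme of
representations of this quiver with relations, and let $G_d$ be the product of
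general linear groups acting on it. Write $\M_\sigma(v,\phi)$ for the stack of
objects of $\P(\phi)$ with numerical class $v$.

\begin{cor}
\label{moduli}
Let $X$ and $A$ be as in Theorem \ref{main}.
\begin{itemize}
\item[(a)] Suppose $\sigma$ is divisorial, $0<\phi<1$, and $\M_\sigma(v,\phi)$
is non-empty. Then there are a dimension vector $d$ and an integral weight
$\theta$ such that
\[\M_\sigma(v,\phi)\isom[\Rep(A,d)^{\theta\text{-ss}}/G_d].\]
Its good moduli space is therefore the projective scheme
$\Rep(A,d)/\!\!/_\theta\, G_d$.\smallskip
\item[(b)] In the situation of (a), with $v\neq0$, the moduli spaces of class $v$
for all stability conditions near $\sigma$ are GIT quotients of the same scheme
$\Rep(A,d)$. Thus wall-crossing at $\sigma$ is a variation of GIT
quotient.\smallskip
\item[(c)] For any ample divisor $H$, and any class $v$ of a sheaf of dimension
$1$ or $2$, the stack of Gieseker $H$-semistable sheaves of class $v$ is empty or
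has the form given in (a).
\end{itemize}
\end{cor}

Part (c) should be compared with the work of \'Alvarez-C\'onsul and King
\cite{ak}, who realise moduli of sheaves on an arbitrary projective scheme inside
moduli of Kronecker modules. Their algebra depends on the Hilbert polynomial, and
the sheaves account for only some of the semistable modules. In Corollary
\ref{moduli} the algebra is fixed and every semistable module occurs. Existence
results for moduli spaces of Bridgeland semistable objects which do not use GIT
can be found in \cite{ahh,lll}.

The proof of Theorem \ref{main} differs from those of \cite{abch,am} in allowing
the polarisation to move. The category $\P(\phi)$ is constant in any connected
family of stability conditions on which $\theta$ is constant. This principle is
the basis of Li's real reduction of stability conditions \cite{li}. In our
setting the direction of $\omega$ in such a family ranges over the whole ample
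cone. We let it approach the fibre class of a ruling, where the inequalities we
need become statements about vector bundles on $\PP^1$.

\begin{remark}
Shifting extends Theorem \ref{main} to all non-integral phases. We make no claim
about integral phases, for which $\theta$ determines the direction of $\omega$.
Apart from the neighbourhoods in Corollary \ref{moduli}(b), we do not treat
stability conditions which are not divisorial.
\end{remark}

\subsection{An example}
\label{eg}

Let $X$ be the blow-up of $\PP^1\times\PP^1$ at $m\geq2$ distinct points, no two
of which lie on a fibre of either projection. All del Pezzo surfaces of degree
at most $6$ are of this form. Write $f$ and $h$ for the classes of the two
rulings, and $e_1,\cdots,e_m$ for the exceptional curves. In Theorem \ref{main} we
can take $T$ to be the sum of the $m+4$ line bundles in the quiver
\[
\xymatrix@C=3em@R=1.3em{
 & \O(f)\ar[r]\ar[ddr] & \O(h+f-e_1)\ar[dr] & \\
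\O\ar[ur]^{2}\ar[dr]_{2} & & \vdots & \O(h+f)\\
 & \O(h)\ar[r]\ar[uur] & \O(h+f-e_m)\ar[ur] & }
\]
where the label $2$ denotes a double arrow (see Example \ref{check}). The
relations are those satisfied by the corresponding sections. Corollary
\ref{moduli} holds with this one quiver for every polarisation, including those
with $K_X\cdot H>0$, which exist when $m$ is large and the points are general.

\section{Walls}

In this section $X$ is any smooth projective surface. We arrange the pairs
$(\sigma,\phi)$ of Theorem \ref{main} into families on which $\P(\phi)$ is
constant, and use these families to bound the phases of sheaves.

\subsection{Constant imaginary part}

Write $\phi^\pm_\sigma(E)$ for the largest and smallest phases of the
Harder-Narasimhan factors of a nonzero object $E$. The following fact is known,
and is developed much further in \cite{li}.

\begin{lemma}
\label{const}
Let $\sigma=(Z,\P)$ and $\sigma'=(Z',\P')$ be stability conditions and take
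$\phi,\phi'\in\R$. Suppose that $\Im(e^{-i\pi\phi'}Z')$ is a positive multiple of
$\Im(e^{-i\pi\phi}Z)$, and that
\[\big|\big(\phi^\pm_\sigma(E)-\phi\big)-\big(\phi^\pm_{\sigma'}(E)-\phi'\big)\big|<1\]
for all nonzero $E$. Then $\P(>\phi)=\P'(>\phi')$ and
$\P(\geq\phi)=\P'(\geq\phi')$.
\end{lemma}

\begin{pf}
See Appendix \ref{app}.
\end{pf}

\subsection{The categories attached to a wall}

\begin{defn}
A \emph{wall} is a pair $(C,\rho)$ with $C\in\NS(X)_\R$ and $\rho>0$. Its
\emph{weight} is the function
\[\vartheta(E)=\ch_2^C(E)-\frac{\rho^2}{2}\,r(E).\]
\end{defn}

Call $H\in\NS(X)_\R$ a \emph{unit polarisation} if it is ample and $H^2=1$. Given
a wall, a unit polarisation $H$ and a number $t\in(-\rho,\rho)$, define $s>0$ and
$\phi_t\in(0,1)$ by $t+is=\rho\, e^{i\pi\phi_t}$, and put
\[\sigma(H,t)=(Z_{H,t},\P_{H,t})=\sigma_{C+tH,\,sH}.\]
For fixed $H$ these stability conditions trace out the usual semicircle.

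Every pair $(\sigma_{B,\omega},\phi)$ with $0<\phi<1$ has the form
$(\sigma(H,t),\phi_t)$ for some wall. To see this write $\omega=sH$ with $H^2=1$,
and take
\begin{equation}
\label{param}
t=s\cot(\pi\phi),\qquad \rho=s/\sin(\pi\phi),\qquad C=B-tH.
\end{equation}

\begin{prop}
\label{indep}
Fix a wall $(C,\rho)$. Then $\Im(e^{-i\pi\phi_t}Z_{H,t})$ is a positive multiple
of $\vartheta$, and the four subcategories
\[\P_{H,t}(>\phi_t),\quad\P_{H,t}(\geq\phi_t),\quad
\P_{H,t}(\leq\phi_t),\quad\P_{H,t}(<\phi_t)\]
of $\D(X)$ are independent of $(H,t)$.
\end{prop}

\begin{pf}
Put $B=C+tH$ and $Z=Z_{H,t}$. Since
$\ch_2^C=\ch_2^B+tH\cdot c^B+\frac12t^2r$ we have
\[\vartheta=\ch_2^B-\frac{s^2}{2}\,r+tH\cdot c^B=-\Re Z+\frac{t}{s}\Im Z
=\frac{\rho}{s}\Im(e^{-i\pi\phi_t}Z).\]
The pair $(\sigma(H,t),\phi_t)$ varies continuously, so by the definition of the
topology on $\Stab(X)$ the inequalities of Lemma \ref{const} hold for nearby
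values of $(H,t)$. The first two subcategories are therefore locally constant.
They are constant because the set of pairs $(H,t)$ is connected. The third and
fourth consist of the objects receiving no nonzero map from the first and second
respectively.
\end{pf}

We denote these four subcategories by $\D_{>}$, $\D_{\geq}$, $\D_{\leq}$ and
$\D_{<}$. Each is closed under extensions.

\subsection{Slope bounds}

Fix a wall $(C,\rho)$. For a unit polarisation $H$ put $\mu_H=H\cdot c^C/r$. Given
a nonzero torsion-free sheaf $F$, let $\mu_H^+(F)$ be the largest slope of a
nonzero subsheaf and $\mu_H^-(F)$ the smallest slope of a nonzero quotient. Then
\[F\in\TT_{C+tH,sH}\iff\mu_H^-(F)>t,\qquad
F\in\FF_{C+tH,sH}\iff\mu_H^+(F)\leq t.\]

\begin{lemma}
\label{slopes}
Let $F$ be a nonzero torsion-free sheaf.
\begin{itemize}
\item[(a)] If $\mu_H^+(F)<\rho$ for some unit polarisation $H$, then
$F\in\D_{<}$.\smallskip
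\item[(b)] If $\mu_H^-(F)>-\rho$ for some unit polarisation $H$, then
$F[1]\in\D_{>}$.\smallskip
\item[(c)] If $F\in\D_{>}$, then $\mu_H^-(F)\geq\rho$ for every unit
polarisation $H$.
\end{itemize}
\end{lemma}

\begin{pf}
For (a), choose $t\in(-\rho,\rho)$ with $t\geq\mu_H^+(F)$. Then
$F[1]\in\P_{H,t}((0,1])$, so all phases of $F$ are at most $0$, whereas
$\phi_t>0$. For (b), choose $t\in(-\rho,\rho)$ with $t<\mu_H^-(F)$. Then
$F\in\P_{H,t}((0,1])$, so all phases of $F[1]$ exceed $1$, whereas $\phi_t<1$.

In (c), Proposition \ref{indep} gives $F\in\P_{H,t}(>0)$ for every $(H,t)$. Thus
$F$ has no nonzero map to $\FF_{C+tH,sH}\subset\P_{H,t}(\leq0)$. Hence
$\mu_H^-(F)>t$ for all $t\in(-\rho,\rho)$.
\end{pf}

\section{Separating tilting bundles}

We next give a condition on a tilting bundle which forces the two notions of
semistability to agree. It bounds cohomological degrees on one side using the
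bundle, and on the other using its image under the Serre functor. Bounds of this
kind underlie the quiver regions of \cite{abch,am}, and were used by Bayer,
Lahoz, Macr\`\i\ and Stellari \cite{blms} to restrict t-structures to the
orthogonal of an exceptional collection.

\begin{defn}
Let $\sigma=(Z,\P)$ be any stability condition on $\D(X)$ and take $\phi\in\R$. A
tilting bundle $U$ \emph{separates} the pair $(\sigma,\phi)$ if
\[U\in\P(>\phi)\quad\text{and}\quad U\tensor\omega_X\in\P(<\phi).\]
\end{defn}

\begin{remark}
\label{open}
The definition reads
$\phi^+_\sigma(U\tensor\omega_X)<\phi<\phi^-_\sigma(U)$. For fixed $U$ it is
therefore an open condition on $(\sigma,\phi)\in\Stab(X)\times\R$.
\end{remark}

\begin{prop}
\label{crit}
Suppose $U$ separates $(\sigma,\phi)$, and put $\theta=\Im(e^{-i\pi\phi}Z)$. Then
$\RHom(U,-)[1]$ identifies $\P(\phi)$ with the category of $\theta$-semistable
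$\End(U)$-modules.
\end{prop}

\begin{pf}
Let $(\B^{\leq0},\B^{\geq0})$ be the t-structure on $\D(X)$ which corresponds to
the standard one under the given equivalence, and identify its heart $\B$ with
the module category. Thus $E\in\B^{\leq0}$ means that $\Hom^i(U,E)=0$ for
$i\geq2$, and $E\in\B^{\geq0}$ means that $\Hom^i(U,E)=0$ for $i\leq0$. The
condition on $U$ gives the first of the inclusions
\begin{equation}
\label{sandwich}
\P(\leq\phi)\subset\B^{\geq0},\qquad\P(\geq\phi)\subset\B^{\leq0}.
\end{equation}
The second follows from the condition on $U\tensor\omega_X$ and Serre duality
\[\Hom^i(U,E)\isom\Hom^{2-i}(E,U\tensor\omega_X)^*.\]
In particular $\P(\phi)\subset\B$. Taking orthogonals in \eqref{sandwich} gives
$\B[1]\subset\P(>\phi)$ and $\B[-1]\subset\P(<\phi)$, so that
\begin{equation}
\label{range}
\B\subset\P\big((\phi-1,\phi+1)\big).
\end{equation}

Take $E\in\B$. Its Harder-Narasimhan filtration gives triangles
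\begin{equation}
\label{two}
E_{>}\lra E\lra E_{\leq},\qquad E_{\geq}\lra E\lra E_{<},
\end{equation}
where the subscripts compare the phases with $\phi$. By \eqref{sandwich}, in each
triangle the first term lies in $\B^{\leq0}$ and the third in $\B^{\geq0}$. The
long exact cohomology sequence for $\B$ then shows that all terms lie in $\B$.
Thus both triangles are short exact sequences of modules. By \eqref{range} we have
$\theta(E_>)>0$ unless $E_>=0$, and $\theta(E_<)<0$ unless $E_<=0$.

Suppose $E$ is $\theta$-semistable. Then $\theta\leq0$ on its submodules and
$\theta\geq0$ on its quotients. Hence $E_>=E_<=0$, and $E\in\P(\phi)$.

Conversely suppose $E\in\P(\phi)$, so that $\theta(E)=0$, and let $N\subset E$ be
a submodule. The composite $N_>\to N\to E$ is injective in $\B$, and it is zero
because $N_>\in\P(>\phi)$. So $N_>=0$. By \eqref{range} the phases of $N$ lie in
$(\phi-1,\phi]$, and therefore $\theta(N)\leq0$.
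\end{pf}

\section{Tilting bundles adapted to a ruling}

Every rational surface $X$ other than $\PP^2$ is obtained from a Hirzebruch
surface $\F_n$ by a sequence of point blow-ups. Fix such a description, let
$p\colon X\to\PP^1$ be the resulting ruling, and let $f$ be the class of a fibre.
The generic fibre $X_\eta$ is a projective line over $\C(\PP^1)$. We write
$F_\eta$ for the restriction to it of a sheaf $F$.

\begin{defn}
A vector bundle $T$ on $X$ is \emph{adapted} if it is globally generated and
$T_\eta$ is a direct sum of copies of $\O$ and $\O(1)$.
\end{defn}

Hille and Perling \cite{hp} proved that all rational surfaces have tilting
bundles. We need adapted ones. The construction in the next lemma is the surface
case of the one used by Bakhtary \cite{bak}; we include the proof in order to
check global generation.

\begin{lemma}
\label{blow}
Let $T$ be an adapted tilting bundle on $X$, and let $\pi\colon X'\to X$ be the
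blow-up of a point $x$, with exceptional curve $e$. Choose $V\in\add(T)$ and a map
$V\to\O_x$ such that $\Hom(T,V)\to\Hom(T,\O_x)$ is surjective. Define $N$ by the
induced sequence
\begin{equation}
\label{elem}
0\lra N\lra\pi^*V\lra\O_e\lra0.
\end{equation}
Then $\pi^*T\oplus N$ is an adapted tilting bundle on $X'$.
\end{lemma}

\begin{pf}
A suitable $V$ exists, for example $\Hom(T,\O_x)\tensor T$. The map $V\to\O_x$ is
nonzero, so in a local basis of $V$ it is evaluation of the first coordinate.
Hence
\begin{equation}
\label{local}
N\isom\O(-e)\oplus\O^{\oplus(r(V)-1)}
\end{equation}
over a neighbourhood of $x$, and $N$ is locally free. It agrees with $\pi^*V$ away
from $e$, so $N_\eta$ has the required form. By Orlov's blow-up formula \cite{or}
the objects $\pi^*T$ and $\O_e$ generate $\D(X')$, and hence so does
$\pi^*T\oplus N$.

Take $i>0$. Since $\pi^*$ is fully faithful and
$\RHom(\pi^*T,\O_e)=\Hom(T,\O_x)$, the choice of $V$ gives
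$\Ext^i(\pi^*T,N)=0$. As $\omega_{X'}|_e=\O_e(-1)$, Serre duality gives
$\RHom(\O_e,\pi^*T)=0$. Using \eqref{elem} we deduce that
\[\Ext^i(N,\pi^*T)=\Ext^i(V,T)=0,\qquad
\Ext^{i+1}(\O_e,N)=\Ext^i(\O_e,\O_e)=0.\]
The exact sequence
\[\Ext^i(\pi^*V,N)\lra\Ext^i(N,N)\lra\Ext^{i+1}(\O_e,N)\]
now shows that $\Ext^i(N,N)=0$. So $\pi^*T\oplus N$ is tilting.

The kernel $N_0$ of $V\to\O_x$ satisfies $\Ext^i(T,N_0)=0$ for $i>0$, and so
corresponds to an $\End(T)$-module. A projective resolution of this module gives a
resolution of $N_0$ by objects of $\add(T)$. Thus $N_0$ is globally generated. By
\eqref{local} the map $\pi^*N_0\to N$ is surjective, so $N$ is globally generated
too.
\end{pf}

\begin{prop}
\label{exist}
The surface $X$ has an adapted tilting bundle.
\end{prop}

\begin{pf}
On $\F_n$ let $h$ be the class of a section with $h^2=n$, so that $\O(h)$ is
globally generated and $p_*\O(h)=\O\oplus\O(n)$. By the projective bundle formula
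\cite{or} the bundle
\[\O\oplus\O(f)\oplus\O(h)\oplus\O(h+f)\]
is tilting, and it is clearly adapted. Now apply Lemma \ref{blow} to each blow-up
in turn.
\end{pf}

\begin{example}
\label{check}
Suppose we blow up distinct points of $\PP^1\times\PP^1$ one at a time. At each
step we can take $V=\O(h+f)$, because every line bundle constructed so far has a
map to $V$ which is nonzero at the next point. The new summand is
$N=\O(h+f-e_i)$. Hence the bundle of Section \ref{eg} is an adapted tilting
bundle.
\end{example}

\section{Twisting a tilting bundle across a wall}

We now prove Theorem \ref{main}. Fix a wall $(C,\rho)$ with weight $\vartheta$.
Our task is to find a line bundle $L$ such that
\begin{equation}
\label{goal}
T\tensor L\in\D_{>}\quad\text{and}\quad T\tensor L\tensor\omega_X\in\D_{<}.
\end{equation}
In Sections \ref{near} to \ref{adapt} we assume that $X\neq\PP^2$ and keep the
ruling $p$. We also fix an ample divisor $H_0$.

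\subsection{Polarisations near the fibre class}
\label{near}

Let $a$ be the least integer greater than $C\cdot f$. The following lemma is the
point at which we use the freedom to change polarisation.

\begin{lemma}
\label{fibre}
Let $F$ be a nonzero torsion-free sheaf, and write $F_\eta=\bigoplus_j\O(a_j)$.
\begin{itemize}
\item[(a)] If $a_j<a$ for all $j$, then $F\in\D_{<}$.\smallskip
\item[(b)] If $F\in\D_{>}$, then $a_j\geq a$ for all $j$.
\end{itemize}
\end{lemma}

\begin{pf}
For $\epsilon>0$ let $H(\epsilon)$ be the unit polarisation proportional to
$f+\epsilon H_0$. Let $I$ be a torsion-free sheaf of rank one with
$\deg I_\eta<a$. Then $f\cdot c^C(I)\leq0$, and since $f^2=0$,
\[\mu_{H(\epsilon)}(I)\leq
\frac{\epsilon\,H_0\cdot c^C(I)}{\sqrt{2\epsilon\,H_0\cdot f+\epsilon^2H_0^2}}.\]
The right-hand side tends to $0$ with $\epsilon$. Hence
\begin{equation}
\label{small}
\mu_{H(\epsilon)}(I)<\rho\quad\text{for all small }\epsilon>0.
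\end{equation}

In (a), the splitting of $F_\eta$ gives a filtration of $F$ by saturated
subsheaves, all of whose factors are sheaves $I$ as above. The number
$\mu^+_{H(\epsilon)}(F)$ is at most the largest slope of a factor. So
\eqref{small} and Lemma \ref{slopes}(a) give the result.

In (b), the projection $F_\eta\to\O(a_j)$ is the restriction of a surjection from
$F$ to a torsion-free sheaf $I$ of rank one. If $a_j<a$ then \eqref{small}
contradicts Lemma \ref{slopes}(c).
\end{pf}

\subsection{A minimal line bundle}

For a line bundle $M$ we have
\[\vartheta(M)=\tfrac12\big(c^C(M)^2-\rho^2\big).\]
If $\deg M_\eta=a$ it follows that, for all integers $b$,
\begin{equation}
\label{step}
\vartheta(M(bf))=\vartheta(M)+b\,(a-C\cdot f).
\end{equation}

Let $S$ be the set of line bundles $M$ with $\deg M_\eta=a$ and
$\vartheta(M)>0$. The ruling has a section and $a>C\cdot f$, so \eqref{step} shows
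that $S$ is non-empty and closed under tensoring by $\O(f)$. For $M\in S$ the
class $c^C(M)$ has positive square and meets the nef class $f$ positively. By the
Hodge index theorem
\begin{equation}
\label{pos}
H\cdot c^C(M)>0\quad\text{for all }M\in S\text{ and all ample }H.
\end{equation}
In particular the integers $H_0\cdot c_1(M)$ are bounded below on $S$. Choose
$L_0\in S$ for which this integer is minimal.

\begin{prop}
\label{line}
For all $b\geq0$ the line bundle $L_0(bf)$ lies in $\D_{>}$.
\end{prop}

\begin{pf}
Put $L=L_0(bf)\in S$ and consider the triangle
\[F\lra L\lra Q,\qquad F\in\D_{>},\quad Q\in\D_{\leq}.\]
We must show that $Q=0$. For every unit polarisation $H$ this triangle comes from
the Harder-Narasimhan filtration of $L$ in $\sigma(H,0)$, by Proposition
\ref{indep}. By \eqref{pos} we have $L\in\A_{C,\rho H}$, and so $F$ and $Q$ also
lie in $\A_{C,\rho H}$. Thus $F$ is a sheaf, and there is an exact sequence
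\[0\lra G\lra F\lra L,\qquad G=H^{-1}(Q),\]
with $G\in\FF_{C,\rho H}$ for every $H$. The sheaves $G$ and $F$ are therefore
torsion-free. Letting the direction of $H$ tend to that of $f$ gives
\begin{equation}
\label{neg}
f\cdot c^C(G)\leq0.
\end{equation}
The phases of $Q$ in $\sigma(H,0)$ lie in $(0,\phi_0]$. So $\vartheta(Q)\leq0$,
and
\begin{equation}
\label{bigger}
\vartheta(F)\geq\vartheta(L)>0.
\end{equation}
In particular $F\neq0$.

By Lemma \ref{fibre}(b), $F_\eta$ is a sum of line bundles of degree at least $a$.
Any map from such a bundle to $L_\eta=\O(a)$ is zero or a split surjection. So
$G_\eta$ is a direct summand of $F_\eta$, and
\[f\cdot c^C(G)\geq(a-C\cdot f)\,r(G).\]
Comparing with \eqref{neg} shows that $r(G)=0$, and hence $G=0$.

Thus $F$ is a nonzero subsheaf of $L$, and $F_\eta=L_\eta$. We can write
$F=L(-\Gamma)\tensor I_W$, where $W$ is a finite subscheme of some length
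$w\geq0$, and $\Gamma\geq0$ is a divisor with $\Gamma\cdot f=0$. Now
\eqref{bigger} reads $\vartheta(L(-\Gamma))-w\geq\vartheta(L)$. Applying
\eqref{step} to both $L_0$ and $L_0(-\Gamma)$, this becomes
\[\vartheta(L_0(-\Gamma))\geq\vartheta(L_0)+w.\]
Hence $L_0(-\Gamma)\in S$, and the minimality of $L_0$ forces $\Gamma=0$. The last
inequality then gives $w=0$. So $F=L$.
\end{pf}

\subsection{Adapted bundles}
\label{adapt}

\begin{prop}
\label{ruled}
Let $T$ be an adapted bundle. Then \eqref{goal} holds for $L=L_0(bf)$ and all
$b\gg0$.
\end{prop}

\begin{pf}
Choose an exact sequence $0\to K\to\O^{\oplus n}\to T\to0$ with $K\neq0$, and fix
a unit polarisation $H$. For large $b$ we have
\[\mu_H^-(K\tensor L)=\mu_H^-(K\tensor L_0)+b\,H\cdot f>-\rho.\]
By Proposition \ref{line} and Lemma \ref{slopes}(b), the outer terms of the
triangle
\[L^{\oplus n}\lra T\tensor L\lra K\tensor L[1]\]
then lie in $\D_{>}$. Hence so does $T\tensor L$.

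Since $K_X\cdot f=-2$, the restriction of $T\tensor L\tensor\omega_X$ to $X_\eta$
is a sum of line bundles of degrees $a-2$ and $a-1$. So this bundle lies in
$\D_{<}$ by Lemma \ref{fibre}(a).
\end{pf}

\subsection{The projective plane}

For completeness we also treat $X=\PP^2$, where the argument is a version of the
one in \cite{abch}. Let $E$ be the slope-stable bundle of rank two defined by the
Euler sequence
\[0\lra\O(-1)\lra\O^{\oplus3}\lra E\lra0.\]
The collection $(\O,E,\O(1))$ is full, strong and exceptional, so
$T=\O\oplus E\oplus\O(1)$ is tilting.

\begin{prop}
\label{plane}
There is an integer $k$ such that \eqref{goal} holds with $L=\O(k)$.
\end{prop}

\begin{pf}
Let $H$ be the class of a line, write $C=cH$, and let $k$ be the least integer
with
\[k-c>\max(\rho,1-\rho).\]
Line bundles on $\PP^2$ are stable in all divisorial stability conditions
\cite[Section 6]{abch}. The bundles $\O(k)$ and $\O(k+1)$ lie in $\A_{C,\rho H}$
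and have $\vartheta>0$, so they lie in $\D_{>}$. By Lemma \ref{slopes}(b) so does
$\O(k-1)[1]$. The Euler sequence then gives $E(k)\in\D_{>}$.

By the minimality of $k$,
\[\mu_H^+(T(k-3))=k-2-c\leq\max(\rho-1,-\rho)<\rho.\]
Thus $T(k-3)\in\D_{<}$ by Lemma \ref{slopes}(a).
\end{pf}

\noindent{Proof of Theorem \ref{main}.}
If $X=\PP^2$ take $T$ as above. Otherwise let $T$ be the adapted tilting bundle of
Proposition \ref{exist}. Given $\sigma$ and $\phi$, define a wall by
\eqref{param}. Propositions \ref{ruled} and \ref{plane} provide a line bundle $L$
satisfying \eqref{goal}, which says that $T\tensor L$ separates $(\sigma,\phi)$.
Now apply Proposition \ref{crit}. \qed

\section{Moduli spaces}

It remains to deduce Corollary \ref{moduli}. We may discard repeated
indecomposable summands of $T$, so that $A$ is given by a quiver with relations.

\subsection{Families}

For a scheme $Y$ of finite type, the objects of $\M_\sigma(v,\phi)$ over $Y$ are
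the perfect complexes on $X\times Y$ whose derived fibres over closed points lie
in $\P(\phi)$ and have class $v$.

\begin{prop}
\label{stack}
Let $\sigma=(Z,\P)$ be any stability condition, and suppose $U=T\tensor L$
separates $(\sigma,\phi)$. Let $d$ be the image of $v$ under $\RHom(U,-)[1]$, and
assume that its entries are non-negative. Then there is an integral weight
$\theta$ such that
\[\M_\sigma(v,\phi)\isom[\Rep(A,d)^{\theta\text{-ss}}/G_d].\]
\end{prop}

\begin{pf}
The relative version of $\RHom(U,-)[1]$ is an equivalence from perfect complexes
on $X\times Y$ to perfect complexes of $A\tensor\O_Y$-modules, and it commutes with
base change. Since $A$ has finite global dimension, a complex of
$A\tensor\O_Y$-modules is perfect as soon as it is perfect over $\O_Y$. Such a
complex has all its derived fibres in degree zero precisely when it is a module
which is locally free over $\O_Y$. So Proposition \ref{crit} gives the required
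isomorphism for the real weight $\theta_0=\Im(e^{-i\pi\phi}Z)$.

Semistability in dimension $d$ depends only on the signs of the finitely many
numbers $\theta_0(d')$ with $0\leq d'\leq d$. The weights giving these signs form a
non-empty cone defined by rational linear equations and strict inequalities. We
take $\theta$ to be any integral point of this cone.
\end{pf}

\subsection{Gieseker stability}

We use the standard description of the large volume limit, which is due to
Bridgeland \cite[Section 14]{br2} for K3 surfaces. For arbitrary surfaces see Lo
and Qin \cite{lq}, and also \cite{mac} and \cite[Section 6]{ms}.

\begin{thm}[Bridgeland, Lo, Qin]
\label{large}
Let $H$ be an ample divisor and $v$ the class of a sheaf of dimension $1$ or $2$.
Put $B=\frac12K_X-nH$, where $n$ is an integer such that $H\cdot c^B(v)>0$. For
$s\gg0$, the $\sigma_{B,sH}$-semistable objects of class $v$ in $\A_{B,sH}$ are
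precisely the Gieseker $H$-semistable sheaves of class $v$.
\end{thm}

\noindent{Proof of Corollary \ref{moduli}.}
In the proof of Theorem \ref{main} we found $L$ such that $T\tensor L$ separates
$(\sigma,\phi)$. The vector $d$ of Proposition \ref{stack} is non-negative because
it is the dimension vector of a module. This gives the isomorphism in (a). The GIT
quotient is projective because $A$ is finite-dimensional \cite[Section 4]{ki}.

For (b), let $\sigma'=(Z',\P')$ be close to $\sigma$, and let $\phi'$ be the phase
of $Z'(v)$ close to $\phi$. By Remark \ref{open} the same bundle $T\tensor L$
separates $(\sigma',\phi')$. Proposition \ref{stack} therefore applies with the
same $d$, and only the weight changes.

For (c), take $\sigma=\sigma_{B,sH}$ as in Theorem \ref{large}. The condition
$H\cdot c^B(v)>0$ says that $Z(v)$ has phase $\phi\in(0,1)$. A perfect complex on
$X\times Y$ whose derived fibres are sheaves is the same thing as a coherent sheaf
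flat over $Y$. So the stack of Gieseker semistable sheaves of class $v$ is
$\M_\sigma(v,\phi)$, and (a) applies. \qed

\appendix

\section{Deformations with constant imaginary part}
\label{app}

\noindent{Proof of Lemma \ref{const}.}
After rotating both stability conditions we can assume that $\phi=\phi'=0$. Put
$\theta=\Im Z$, so that $\Im Z'$ is a positive multiple of $\theta$. By symmetry it
is enough to prove the inclusions $\P(>0)\subset\P'(>0)$ and
$\P(\geq0)\subset\P'(\geq0)$.

Take $E\in\P(>0)$. Then $E\in\P'(>-1)$, so there is a triangle
\[F\lra E\lra Q,\qquad F\in\P'(>0),\quad Q\in\P'\big((-1,0]\big).\]
In particular $\theta(Q)\leq0$. Since $F[1]\in\P'(>1)\subset\P(>0)$, the triangle
shows that $Q\in\P(>0)$. We also have $Q\in\P'(\leq0)\subset\P(<1)$. But $\theta$
is positive on the nonzero objects of $\P((0,1))$. Hence $Q=0$ and $E\in\P'(>0)$.

Now take $E\in\P(\geq0)$, and form the corresponding triangle with
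$F\in\P'(\geq0)$ and $Q\in\P'((-1,0))$. The same argument gives $Q\in\P([0,1))$,
so $\theta(Q)\geq0$. As $\theta$ is negative on the nonzero objects of
$\P'((-1,0))$, we again have $Q=0$. \qed

\begin{thebibliography}{99}

\bibitem{ahh} J. Alper, D. Halpern-Leistner and J. Heinloth, Existence of moduli
spaces for algebraic stacks, Invent. Math. 234 (2023).

\bibitem{ak} L. \'Alvarez-C\'onsul and A. King, A functorial construction of moduli
of sheaves, Invent. Math. 168 (2007).

\bibitem{ab} D. Arcara and A. Bertram, Bridgeland-stable moduli spaces for
$K$-trivial surfaces, J. Eur. Math. Soc. 15 (2013).

\bibitem{abch} D. Arcara, A. Bertram, I. Coskun and J. Huizenga, The minimal model
program for the Hilbert scheme of points on $\PP^2$ and Bridgeland stability, Adv.
Math. 235 (2013).

\bibitem{am} D. Arcara and E. Miles, Projectivity of Bridgeland moduli spaces on
del Pezzo surfaces of Picard rank 2, Int. Math. Res. Not. (2017).

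\bibitem{bak} P. Bakhtary, Tilting bundles on blowups along smooth centers,
arXiv:2612.43269.

\bibitem{ba} W. Barth, Moduli of vector bundles on the projective plane, Invent.
Math. 42 (1977).

\bibitem{blms} A. Bayer, M. Lahoz, E. Macr\`\i\ and P. Stellari, Stability
conditions on Kuznetsov components, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).

\bibitem{bmw} A. Bertram, C. Martinez and J. Wang, The birational geometry of
moduli spaces of sheaves on the projective plane, Geom. Dedicata 173 (2014).

\bibitem{bo} A. Bondal, Representations of associative algebras and coherent
sheaves, Math. USSR Izv. 34 (1990).

\bibitem{br1} T. Bridgeland, Stability conditions on triangulated categories, Ann.
of Math. 166 (2007).

\bibitem{br2} T. Bridgeland, Stability conditions on K3 surfaces, Duke Math. J. 141
(2008).

\bibitem{hp} L. Hille and M. Perling, Tilting bundles on rational surfaces and
quasi-hereditary algebras, Ann. Inst. Fourier 64 (2014).

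\bibitem{ki} A. King, Moduli of representations of finite-dimensional algebras,
Quart. J. Math. Oxford 45 (1994).

\bibitem{li} C. Li, A real reduction of stability conditions, preprint (2025).

\bibitem{lll} C. Li, Z. Liu, Z. Liu, E. Macr\`\i, A. Perry, P. Stellari and X. Zhao,
Stability conditions and moduli spaces on projective families, arXiv:2607.28411.

\bibitem{lq} J. Lo and Z. Qin, Mini-walls for Bridgeland stability conditions on
the derived category of sheaves over surfaces, Asian J. Math. 18 (2014).

\bibitem{mac} A. Maciocia, Computing the walls associated to Bridgeland stability
conditions on projective surfaces, Asian J. Math. 18 (2014).

\bibitem{ms} E. Macr\`\i\ and B. Schmidt, Lectures on Bridgeland stability, in
Moduli of curves, Lect. Notes Unione Mat. Ital. 21, Springer (2017).

\bibitem{mai} A. Maiorana, Moduli of semistable sheaves as quiver moduli, preprint
(2017).

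\bibitem{oh} R. Ohkawa, Moduli of Bridgeland semistable objects on $\PP^2$, Kodai
Math. J. 33 (2010).

\bibitem{or} D. Orlov, Projective bundles, monoidal transformations, and derived
categories of coherent sheaves, Russian Acad. Sci. Izv. Math. 41 (1993).

\end{thebibliography}

\end{document}
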